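\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{conj}[theor]{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\title{Lang's hyperbolicity conjecture and a residue theorem for random entire curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a complex projective variety of any dimension, containing an entire curve. Lang conjectured that some subvariety of $X$ is not of general type. We prove this when the area measure of the curve is doubling. Assuming that algebraic foliations have non-dicritical models, we also prove it for every $X$ that contains no entire curve of lower order at most $1$. In neither case is the curve required to satisfy a differential equation.
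\end{abstract}

\section{Introduction}

An entire curve in a complex projective variety $X$ is a non-constant holomorphic map $\C\to X$. By Brody's theorem, $X$ is Kobayashi hyperbolic exactly when there is no such map. Lang proposed the following algebraic criterion (see \cite{Lang}).

\begin{conj}[Lang]\label{CL}
If $X$ contains an entire curve, then some positive-dimensional subvariety of $X$ is not of general type.
\end{conj}

For subvarieties of abelian varieties this is the Bloch--Ochiai theorem. McQuillan proved it for surfaces with $c_1^2>c_2$, by studying entire leaves of foliations (see \cite{McQ}), and Guo, Hou and Xie have recently treated all surfaces (see \cite{GHX}). In any dimension, Demailly showed that an entire curve in a variety of general type satisfies an algebraic differential equation (see \cite{Dem}). On a surface, one equation makes the curve a leaf of a foliation by curves. In higher dimension it leaves arbitrary functions, and the conjecture is open, although a proof of its arithmetic counterpart has been announced (see \cite{OAI}).

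Fix an embedding of $X$ in a projective space. For an entire curve $f$, let $\mu_f=|f'|^2dx\,dy$ be the pull-back of the Fubini--Study form. The \emph{lower order} of $f$ is $\liminf_{r\to\infty}\log\mu_f(D_r)/\log r$. We call $f$ \emph{doubling} if there is a constant $C$ with $\mu_f(D(z,2r))\le C\mu_f(D(z,r))$ for all $z$ and $r$. Elliptic functions are doubling, and the exponential is not.

Part of our result depends on the following form of resolution of singularities. In dimension at most three it is provided by the work of Seidenberg, Cano and McQuillan--Panazzolo (see \cite{Cano}, \cite{MP}).

\begin{conj}\label{CR}
Let $\mathcal G$ be a foliation on a variety over an algebraically closed field of characteristic $0$. There is a birational smooth projective orbifold such that every divisorial valuation centred in the singular locus of $\mathcal G$ on this orbifold is invariant.
\end{conj}

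We prove:

\begin{theor}\label{main}
Conjecture \ref{CL} holds for $X$ in each of the following cases.
\begin{itemize}
\item[(a)] $X$ contains a doubling entire curve.
\item[(b)] $X$ contains no entire curve of lower order $\le1$, and Conjecture \ref{CR} is true.
\end{itemize}
\end{theor}

{\bf Remark.} This falls short of Conjecture \ref{CL}. Case (a) is unconditional. Case (b) is conditional: it shows that, granted resolution of foliations, a counterexample must contain an entire curve of lower order at most $1$. We do not know how to exclude such curves.

Here is the idea of the proof. McQuillan's argument attaches a degree to line bundles along the curve, and then uses the Bott connection to bound the degree of the conormal bundle of the foliation. Two things are missing in higher dimension.

The first is a foliation. We find one by showing that the differentials of positive slope generate a differential module of finite rank. This is done by playing Demailly's theorem against the algebraicity argument of Bost, Bogomolov--McQuillan and Campana--P\u aun (see \cite{Bost}, \cite{BM}, \cite{CP}).

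The second is a residue theorem, for on $\C$ a line bundle with a connection may have any degree. We replace the curve by a random one, obtained by rescaling at a random point as in Benjamini--Schramm \cite{BS}, and prove that residues have mean zero under either hypothesis of Theorem \ref{main}. In case (b) the proof adapts the integral estimate of Jones and Wolff for harmonic measure \cite{JW}. Measured families of planes are also used in \cite{GHX}, where the exponent $1$ appears in Theorem 9.1. Invariant measures on Brody curves are combined with movable classes in \cite{MD}.

Section \ref{prel} contains the construction of random curves, the residue theorem and a lemma on valuations. Theorem \ref{main} is proved in section \ref{proof}.

{\bf Notations.} $D(z,r)$ is the disc of centre $z$ and radius $r$, and $D_r=D(0,r)$. ``Affine map'' means $z\mapsto az+b$ with $a>0$. For a curve $g$ we write $\mu=\mu_g$ and $s(z)=1/|g'(z)|$. The symbols $T,N,m$ with a radius as argument are those of Nevanlinna theory.

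\section{Preliminaries}\label{prel}

We assume throughout that $X$ contains an entire curve and that (a) or (b) holds.

In case (a), the curves with a given doubling constant and $\mu(D_1)=1$ form a compact set, since their area cannot concentrate. We fix a minimal non-empty set $\mathcal K$ of curves with this doubling constant which is stable under affine maps and closed under non-constant limits.

In both cases, rescalings of locally bounded area form a normal family. In case (b) this is because a bubble would have order $0$.

\subsection{Random entire curves}

A random entire curve $g$ is \emph{unimodular} if
\begin{equation}\label{MT}
\E\int t(g,0,w)\,d\mu(w)=\E\int t(g,z,0)\,d\mu(z)
\end{equation}
for every Borel function $t(g,z,w)\ge0$ that is invariant under affine changes of variable. This property survives conditioning on an affine-invariant event.

\begin{prop}\label{exist}
There is a unimodular random entire curve in $X$. In case (a) it may be taken in $\mathcal K$.
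\end{prop}

\begin{proof}
We begin with a version of \cite[Lemma 2.3]{BS}. Let $\Sigma\subset\C$ be finite, let $\rho$ be a positive function and let $L>1$. Let $B(\Sigma,\rho,L)$ be the set of $z$ such that $\Sigma\cap D(z,L\rho(z))$ has diameter at least $\rho(z)/L$. Then
\begin{equation}\label{BSL}
\int_{B(\Sigma,\rho,L)}\rho^{-2}\le C_L\,\#\Sigma .
\end{equation}
Indeed, order $\Sigma$ so that each point $p$ maximises its distance $t(p)$ to its predecessors. The points with $t(p)\ge t$ are $t$-dense in $\Sigma$. So for $z$ in this set there is $p\in D(z,2L\rho(z))$ with $\rho(z)/4L\le t(p)\le4L\rho(z)$. Each $p$ accounts for a bounded part of the integral.

Let $f$ be a Brody curve, taken in $\mathcal K$ in case (a). Its area is infinite and grows polynomially. Let $r\to\infty$ along a sequence with $\mu_f(D_{4r})\le CA$, where $A=\mu_f(D_r)$. Put $f_z(w)=f(z+s(z)w)$. For fixed $\tau>0$, the points of $D_{2r}$ with $s\ge\tau r$ have mass $O(1)$ and may be ignored. For $K>0$, Vitali's lemma gives a set $\Sigma_K$ of at most $CA/K$ points, whose distance function $d_K$ satisfies $\mu_f(D(z,d_K(z)/3)\cap D_{4r})\le K$ for all $z$.

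Fix $\eta>0$. Take $L$ large, then $K$ small, and write $d=d_K$. The points with $d\ge r/L$ have mass $O(1)$. Let $z\notin B(\Sigma_K,d,L)$ be one of the other points, and let $p\in\Sigma_K$ be nearest to it. On the annulus $N_z=\{L^{-1/2}<|w-p|/d(z)<L^{1/2}\}$ we have $d(w)\asymp|w-p|$, so $f$ maps $N_z$ into a small chart. The Laurent expansion gives
$$|f'(z)|^2\le CL^{-1}d(z)^{-2}\mu_f(N_z).$$
By Fubini's theorem these points have mass at most $CL^{-1}(\log L)A$. By \eqref{BSL}, the points of $B(\Sigma_K,d,L)$ with $|f'|d<\tau$ have mass at most $\tau^2C_LA/K$. So for small $\tau$, and outside a set of mass $\eta A$, the map $f_z$ has bounded area on $D_{\tau/3}$.

Next, for each integer $L$, apply \eqref{BSL} to $\rho=s$ and $\Sigma_K$, with $K$ large in terms of $L$ and $\eta$. Outside a set of mass $2^{-L}\eta A$, the area of $f_z$ on $D_{L/2}$ minus one disc of radius $2/L$ is bounded.

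Choose $z$ at random according to $\chi(z/r)d\mu_f$, where $\chi\ge0$ is Lipschitz, equal to $1$ on $D_1$ and supported in $D_2$. By the above, a subsequence of $f_z$ converges in law, for local convergence in measure of the map and its derivative. The limit $g$ is holomorphic off at most one point $p\ne0$, and $|g'(0)|=1$. It is enough to check \eqref{MT} for bounded continuous $t$ supported where $|z-w|/s(z)$ and $(s(w)/s(z))^{\pm1}$ are bounded. For these it follows from Fubini's theorem, as $\chi(z/r)-\chi(w/r)\to0$.

In case (a) doubling excludes the point $p$. In case (b), if $p$ is non-removable with positive probability, we condition on this and replace $g$ by $g(p-pe^w)$. To get \eqref{MT} for this curve, sum $t$ over the deck translations.
\end{proof}

We fix such a $g$. In case (b) we condition so that its lower order exceeds a fixed $\alpha\in(1,2)$.

Take an independent random system of dyadic squares whose law is invariant under affine maps. Let $Q_n(z)$ be the largest square containing $z$ with $\mu$-mass at most $n$, and put $Q_n=Q_n(0)$. If a measure $\beta$ on $\C$ depends equivariantly on the data, its \emph{intensity} is
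$$I(\beta)=\E\big(\beta(Q_n)/\mu(Q_n)\big).$$
By \eqref{MT}, the origin is distributed in $Q_n$ according to $\mu$. So $I(\beta)$ does not depend on $n$. If $I(|\beta|)<\infty$, the ratio $\beta(Q_n)/\mu(Q_n)$ is a reverse martingale and converges to an invariant random variable. Besicovitch's covering theorem in $Q_n$ gives, as $n\to\infty$,
\begin{equation}\label{max}
I\big(\nu|_{\{z\,:\,\beta(D(z,t))>\lambda\nu(D(z,t))\text{ for some }t\}}\big)\le C\,I(\beta)/\lambda
\end{equation}
for positive equivariant measures $\beta$ and $\nu$.

\begin{lemma}\label{rank}
In case (b), let $G\subset\C$ be an equivariant set. Almost surely, if $0\in G$ then
$$\mu\big(G\cap\{s\ge s(0)\}\cap D_r\big)\ge\mu(D_{r/\log^3r})^{1-o(1)}.$$
In particular $\mu(D_r)\le r^{2+o(1)}$.
\end{lemma}

\begin{proof}
By Borel--Cantelli, for large $\ell$ the square of side $\ell$ containing $0$ contains $D_{\ell/\log^2\ell}$. So for large $i$ at most $i^2$ squares containing $0$ have mass in $(2^i,2^{i+1}]$. Inside $Q_{2^{i+1}}$ the squares of mass $>2^i$ form a chain. In any member $Q$ of the chain, the points $z\in G$ with $\mu(G\cap Q\cap\{s\ge s(z)\})\le2^i/i^4$ have mass at most $2^i/i^4$. Hence the origin is such a point, for one of the top $i^2$ members, with probability at most $i^{-2}$. Borel--Cantelli gives the inequality. For the last statement, note that $\mu$ has density at most $s(0)^{-2}$ on $\{s\ge s(0)\}$.
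\end{proof}

\subsection{An inequality of Jones--Wolff type}

\begin{lemma}\label{JW}
Let $0<\eps<1/2$. Let $v$ be smooth and real near $\overline D_2$, with $\int_{D_2}|\nabla v|^{3/2}\le B$ and $|\nabla^2v|\le\eps^{-4}$. Put $M=\int_{D_2}(\Delta v)_-$. Then for some $\rho\in[3/2,2]$,
$$\int_{D_\rho}(\Delta v)_+\log(|\nabla v|+\eps)\ge-C_B-CM\log(1/\eps),$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Add to $v$ a random linear form of norm at most $\eps$. We obtain a Morse function $w$ with
\begin{equation}\label{av}
\int(\Delta w)_-\log^+(1/|\nabla w|)\le CM\log(1/\eps).
\end{equation}
Choose $\rho$ so that $\partial D_\rho$ contains no critical point and $\int_{\partial D_\rho}|\nabla w|^{3/2}\le C_B$. Let $\varkappa=\dv(\nabla w/|\nabla w|)$ be the curvature of the level curves. We have
$$\Delta w\,\log|\nabla w|=\dv\big((\log|\nabla w|-1)\nabla w\big)+|\nabla w|\varkappa .$$
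The divergence integrates to $O_B(1)$. By the coarea formula, the last term integrates to $\int dt\int_{w=t}\varkappa$. A level arc ending on the circle has bounded total curvature, and the number of ends integrates to at most $\int_{\partial D_\rho}|\nabla w|$. A closed level curve contributes $2\pi$, unless it is the outer boundary of a component $U\Subset D_\rho$ of $\{w>t\}$; then it contributes $-2\pi$. Let $n(t)$ be the number of such components. In view of \eqref{av}, it remains to show that $\int n(t)dt\le CM\log(1/\eps)$.

If $U$ has area $a(t)$, the isoperimetric inequality gives
$$4\pi a\le\int_{\partial U}|\nabla w|\cdot\int_{\partial U}|\nabla w|^{-1}\le-a'\int_U(\Delta w)_- .$$
Divide by $a$, sum over $U$ and integrate in $t$. We get
$$4\pi\int n(t)\,dt\le\int(\Delta w)_-(x)\log(4\pi/a_x)\,dx,$$
where $x$ runs over the union of these components and $a_x$ is the infimum of the areas of those containing $x$. By Taylor's formula each of them contains a disc of radius $\eps^4|\nabla w(x)|$. We conclude by \eqref{av}.
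\end{proof}

\subsection{The residue theorem}

By a \emph{homogeneous expression} we mean a fixed rational function of the affine coordinates of $g$ and their derivatives, homogeneous when $d/dz$ has weight $1$. We suppose that it is almost surely defined on $g$ and not identically zero.

\begin{theor}\label{res}
\begin{itemize}
\item[(i)] The divisor $\kappa$ of a homogeneous expression satisfies $I(|\kappa|)<\infty$ and $I(\kappa)=0$.
\item[(ii)] Let $V$ be a homogeneous expression of weight $1$ with only simple poles and integer residues. Let $\kappa$ be its divisor of residues. If $I(|\kappa|)<\infty$, then $I(\kappa)=0$.
\item[(iii)] In case (a), the condition $I(|\kappa|)<\infty$ in (ii) holds if $\kappa_-$ is bounded by the sum of the polar divisors of finitely many homogeneous expressions.
\end{itemize}
\end{theor}

\begin{proof}[Proof in case (a)]
By minimality, a homogeneous differential polynomial which vanishes on one member of $\mathcal K$ vanishes on all. Normalise $g\in\mathcal K$ by $\mu(D_1)=1$. By compactness, a given expression has boundedly many zeros and poles in $D_2$. It is also bounded on some circle of radius in $[1,2]$ whose distance to the poles is bounded below.

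Under the hypothesis of (iii), the residue formula therefore bounds $|\kappa|$ inside this circle. After subtracting polar parts, the maximum principle gives in general
$$\int_{D_1}|V|\le C(1+|\kappa|(D_2)).$$

Define $\rho(w)$ by $\mu(D(w,\rho(w)))=1$. Take a bump function $\chi$ on $D_1$, and normalise $\chi((z-w)/\rho(w))$ to a kernel $k(z,w)$ with $\int k(z,w)d\mu(w)=1$. By doubling, $k$ and $\rho(w)\nabla_zk$ are bounded. Then \eqref{MT} gives $I(|\kappa|)=\E\int k(z,0)d|\kappa|(z)$, which proves (iii). It also gives $\E|\kappa|(D_{2\rho(0)})\le CI(|\kappa|)$, so the following integrals converge absolutely:
$$-\pi I(\kappa)=\E\int V(z)\,\bar\partial_zk(z,0)\,dx\,dy=I\Big(V(z)\,\bar\partial_z\Big(\int k(z,w)\,d\mu(w)\Big)dx\,dy\Big)=0.$$
Statement (i) follows by taking logarithmic derivatives.
\end{proof}

For case (b) we need the

\begin{prop}\label{fin}
In case (b), let $h$ be a meromorphic function of finite order, which depends equivariantly on $g$ up to a constant factor. If its divisor $\kappa$ has $I(|\kappa|)<\infty$, then $I(\kappa)=0$.
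\end{prop}

\begin{proof}
Suppose not. Inverting $h$ and conditioning, we may suppose that $\lim\kappa(Q_n)/\mu(Q_n)>0$ and that the order of $h$ is bounded. Fix $1<\alpha'<\alpha$ and a small $\eta>0$.

\emph{We first make $\kappa$ nearly positive.} Choose $K$, then $n$, then $L$ large. Consider the squares $Q=Q_n(z)$, of side $\ell$ and centre $c$, such that
$$\kappa(Q)>0,\qquad\mu(Q)\ge1/L,\qquad\mu(D(c,4K\ell))\le L.$$
Convolve $\kappa|_Q$ with a radial bump of radius $K\ell$. This changes $\log|h|$ only on $D(c,2K\ell)$. These discs are locally finite, and for large $r$ those meeting $D_r$ have $K\ell\le r$. We obtain a function $u$ with $\Delta u=2\pi(\nu+\beta)$, where $\nu$ is the sum of the bumps of mass $\kappa(Q)$ centred at the points $c$. Each of these squares contributes at most $C|\kappa|(Q)/K$ to $|\beta|$. So we can arrange that $I(|\beta|)\le\eta I(\nu)$.

Put $\kappa'=\nu+\beta$ and $U=2\partial u/\partial z$. The form $U\,dz$ is equivariant. By \eqref{max} and Lemma \ref{rank}, all these measures grow at most like $r^{2+o(1)}$. Hence there is an integer $m\ge3$, independent of $\eta$, such that the mean of $|U|$ on $D_r$ is $O(r^{m-1})$.

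Call $z$ \emph{regular} if, for a constant $B$ and with $s=s(z)$,
\begin{itemize}
\item $\mu(D(z,t))\ge(t/s)^\alpha/B$ for $t\ge s$;
\item $\mu(D(z,t))\le B\nu(D(z,t))$ for all $t$;
\item the mean of $|U|$ on $D(z,t)$ is at most $B/s$ for $t\le s$.
\end{itemize}
By \eqref{max}, $\nu$-almost every point is regular for some $B$. Choose $B$ so that $\beta^*=|\beta|+\nu|_{\rm irregular}$ has intensity at most $2\eta I(\nu)$. Let $G$ be the set of regular $z$ with $\beta^*(D(z,t))\le\sqrt\eta\,\nu(D(z,t))$ for all $t$. By \eqref{max}, $I(\nu|_G)>0$. As $\nu\ll\mu$, we have $I(\mu|_G)>0$.

\emph{Next we choose a disc on which $U$ is controlled.} Fix a sample with $0\in G$. By Lemma \ref{rank}, the restriction $\mu_r$ of $\mu$ to $G\cap\{s\ge s(0)\}\cap D_r$ satisfies $\mu_r(\C)/r^{\alpha'}\to\infty$. Choose a disc $D(z,t)$, centred in this set, which maximises $\mu_r(D(z,t))/t^{\alpha'}$ up to a factor $2$. Since $\mu_r$ has bounded density, $t$ and $\nu(D(z,t))$ tend to infinity with $r$. The normalised restriction $\sigma$ of $\mu_r$ to this disc gives mass at most $C(t'/t)^{\alpha'}$ to every disc of radius $t'$. We move the origin to $z$.

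Choose $R\ge t$ maximising $\nu(D_R)R^{-m-1/2}$. From now on put $n=\nu(D_R)$ and $b=n(t/R)^{m+1/2}$. Then $|\kappa'|(D_{t'})\le2n(t'/R)^{m+1/2}$ for $t'\ge t$. By Liouville's theorem,
$$U(z)=q(z)+\int_{|p|\le2t}\frac{d\kappa'(p)}{z-p}+\int_{|p|>2t}\Big(\frac zp\Big)^m\frac{d\kappa'(p)}{z-p},$$
where $q$ is a polynomial of degree $<m$. Both integrals are $O(b/t)$ in $L^1(\sigma)$; for the first one this uses $\alpha'>1$. So is $U$, because regular points of $D_t$ satisfy $t/s\le C\nu(D_{2t})$. Since $\sigma$ cannot concentrate near $m-1$ points, $q=O(b/t)$ on $D_t$. Therefore $q=O(n/R)$ on $D_{3R}$. Expanding the last kernel for $|p|\le6R$, we find
$$|U(z)|\le Cn/R+\int_{D_{6R}}\frac{d|\kappa'|(p)}{|z-p|}\qquad(z\in D_{3R}).$$
The constants may depend on $\eta$, but not on $r$.

\emph{Finally we apply Lemma \ref{JW}.} Put $\eps=n^{-1/\alpha'}$, and let $v$ be the mollification of $u(Rz)/n$ at radius $\eps$. By the last estimate, $v$ satisfies the hypotheses of the lemma with a bound independent of $r$.

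A regular point of $D_{3R}$ has $s\ge R(Cn)^{-1/\alpha}\ge2\eps R$. So $|\nabla v|\le C/(\eps n)$ within distance $\eps$ of the corresponding rescaled point. There we have $\log(|\nabla v|+\eps)\le-c\log n$ for large $n$, where $c>0$ depends only on $\alpha'$. The regular part of $\nu$ contributes mass at least $1$ to $\Delta v$ on $D_{3/2}$. The rest of $\Delta v$ has total variation at most $C_m\sqrt\eta$ on $D_2$, and $|\log(|\nabla v|+\eps)|\le3\log n$ everywhere. The lemma gives
$$(c-C_m'\sqrt\eta)\log n\le C_\eta .$$
For small $\eta$ this contradicts $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{res} in case (b)]
Let $\kappa\ge0$ be an equivariant divisor whose counting function, about any centre, is at most $C_0T(r,g)+O(\log r)$. Then $I(\kappa)<\infty$. Indeed, suppose $\nu\le\kappa$ has finite intensity $K$. By \eqref{max} there is a centre at which $\mu(D)\le(2C/K)\nu(D)$ for all discs $D$. So $K\le2CC_0$. Since $g$ has finite order, (i) now follows from the lemma on the logarithmic derivative and Proposition \ref{fin}.

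For (ii), write $V=h'/h$. We must show that $h$ has finite order. As $|\kappa|(D_r)\le r^{2+o(1)}$, the function
$$\Xi=V''-2\int(z-p)^{-3}d\kappa(p)$$
is entire. It is equivariant of weight $3$, and $m(r,\Xi)\le C_0T(r,g)+O(\log r)$. By the first paragraph and Proposition \ref{fin}, such a function is either zero or free of zeros. In the second case $\Xi=e^P$ with $P$ a polynomial. The same alternative applies to $e^P-(P')^3$, which forces $P$ to be constant. So $\Xi$ is constant, and $h$ has finite order.
\end{proof}

\subsection{Valuations transverse to a vector field}

Let $k$ be a countable algebraically closed field of characteristic $0$. Let $F/k$ be finitely generated, of transcendence degree $n$. Call a discrete valuation $w$ of $F/k$ \emph{transverse} if some $k$-derivation of $F$ preserves $\cO_w$ and takes a uniformiser to a unit.

\begin{lemma}\label{transv}
There are only countably many transverse valuations. Suppose that $w$ is transverse and not divisorial, and that $y_1,\dots,y_l\in\cO_w$ generate $F$. Then there are non-zero $s_m\in F$, polynomials of degree at most $m$ in the $y_a$, with $w(s_m)/m\to\infty$.
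\end{lemma}

\begin{proof}
We may identify the completion with $\kappa((t))$, where $\kappa$ is the residue field, in such a way that $\theta=t\,d/dt$ preserves $F$. Each $y=y_a$ then satisfies a polynomial equation in $y,\theta y,\dots$ whose partial derivatives do not all vanish on $y$.

As in \cite{Mal}, write $y=y_0+t^c\psi$, where $y_0$ is a polynomial, $\psi(0)=0$ and $c$ is large. Taylor's formula turns the equation into
$$P(\theta)\psi=t\,\Phi(t,\psi,\theta\psi,\dots),$$
where $P$ and $\Phi$ are polynomials over $\kappa$ and $P(j)\ne0$ for $j\ge1$. So $w$ is determined by finitely many integers and the isomorphism type over $k$ of a finite subset of $\kappa$. This proves countability.

Let $A\subset\kappa$ be the algebra generated by this finite set. By induction, the $j$-th coefficient of $\psi$ is a polynomial of degree at most $j$ in the coefficients of $\Phi$, and of degree at most $j/e$ in each $1/P(e)$. Let $\Delta_i$ be the product of the $P(e)^{\lfloor i/e\rfloor}$ over all $e\le i$ and all the generators. Take a polynomial of degree $m\le i$ in the $y_a$. Its first $i$ coefficients, multiplied by $\Delta_i$, are elements of $A$ of degree $O(i\log i)$.

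If $w$ is not divisorial, then $\dim A\le n-2$. So vanishing to order $i$ imposes $O(i^{n-1}\log^ni)$ linear conditions, on a subspace of $F$ of dimension at least $m^n/n!$. Take $i=\lceil m^{1+1/n}\rceil$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

{\it Outline of the proof.}

By Theorem \ref{res}, the differential field of $g$ has a product formula, and its derivation preserves integrality at every place. So it resembles the function field of a curve of genus one (Step I). We suppose that $g$ is dense in a variety $Y$ of general type. Then $\Omega_Y$ has a part $P_0$ of positive slope.

If the derivatives of $P_0$ span a space of infinite dimension, the differentials of order at most $K$ contain a subspace whose degree grows linearly in $K$. Steps III and IV show that their total degree is at most $o(K)$. So there are many vector fields of positive slope, and Step II rules these out. Hence $P_0$ lies in the conormal space of a foliation, whose Bott connection contradicts the residue theorem (Step V).

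{\it The proof.}

{\bf Step I.} Places and slopes.

Let $k\subset\C$ be a countable algebraically closed field of definition of $X$. After conditioning, $g$ meets a fixed standard affine chart. The homogeneous differential polynomials over $k$ that vanish on $g$ generate a prime differential ideal. By the Ritt--Raudenbush theorem there are only countably many such ideals, so we may suppose that this one does not depend on $g$.

Let $\K$ be the fraction field of the quotient, $\delta$ its derivation and $\F$ its subfield of weight $0$. Let $Y$ be the smallest subvariety over $k$ containing $g(\C)$. Then $\dim Y>0$ and $k(Y)\subset\F$.

{\it We suppose that $Y$ is of general type, and replace it by a smooth projective model.}

A \emph{place} is a pair $(g,z)$, where $z$ is a zero or a pole of a non-zero homogeneous element of $\K$. We extend $\ord_z$ to a valuation of $\K$ by taking the minimum over homogeneous components. Its ring $\cO$ is stable under $\delta$, and has a homogeneous uniformiser $t$ with $\delta t\in\cO^*$. For a function $a$ on places, let $\int a$ be the intensity of the measure with mass $a(g,z)$ at $z$. Theorem \ref{res} gives
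$$\int|\ord\varphi|<\infty,\qquad\int\ord\varphi=0$$
for homogeneous $\varphi\ne0$. So $\F$ is a proper adelic curve without archimedean places, in the sense of \cite{CM}.

We shall consider finite-dimensional graded $\K$-vector spaces $W$ with a graded lattice at every place. Their parts of weight $0$ are adelic vector bundles over $\F$. We put $\deg W=\int\ord e$, for a homogeneous generator $e$ of $\det W$. All subspaces are graded, and subspaces and quotients carry the induced lattices. A map is \emph{integral} if it preserves the lattices. We use Harder--Narasimhan filtrations and the inequality
$$\mu_{\min}(W\otimes W')\ge\mu_{\min}(W)+\mu_{\min}(W')$$
(see \cite[chap.\ 4 and 7]{CM}).

A \emph{model} is a smooth projective $k$-variety $M\to Y$ with $k(Y)\subset k(M)\subset\F$. A vector bundle on $M$ has lattices, given by its stalks at the centres of the places. Effective divisors have degree $\ge0$, and hence so do pseudo-effective ones. Ample divisors on $Y$ have positive degree, because $g$ is not constant. Therefore $\deg\Omega_Y>0$. Let $P_0$ be the first step of the Harder--Narasimhan filtration of $\Omega_Y$, and let $\mu_0>0$ be its slope.

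{\bf Step II.} Vector fields of positive slope.

\begin{lemma}\label{pos}
For every $\eps>0$ there is a model $M$ such that every subspace of $T_M\otimes\F$ with $\mu_{\min}\ge\eps$ maps to zero in $T_Y\otimes\F$.
\end{lemma}

\begin{proof}
Let $E_M$ be the largest such subspace. These form an inverse system, whose limit $\g$ is a space of derivations of $\F$. The image $\g_M$ of $\g$ in $T_M\otimes\F$ is the image of $E_{M'}$ for a large $M'$. So $\mu_{\min}(\g_M)\ge\eps$. Suppose that $d=\dim\g_Y>0$.

Starting from any model $M_0$, choose $M_{i+1}\to M_i$ on which $\g_{M_i}$ extends to a subbundle of the pull-back of $T_{M_i}$. At any place, the following holds.

$(*)$ {\it If $\xi_i\in\g$ is integral on $M_{i-1}$ for $1\le i\le j$, then on $k(M_0)$ the word $\xi_j\cdots\xi_1$ differs by an $\F$-combination of shorter non-empty words from an operator taking the local ring of $M_0$ into $\cO$.}

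To see this, expand the $\xi_i$ one after the other in local frames of these subbundles, lifted to $\g$. The coefficients are integral, and moving them to the left produces only shorter words. The $i$-th frame takes the local ring of $M_{i-1}$ into that of $M_i$.

By $(*)$, the bracket induces an integral map $\g_{M_1}^{\otimes2}\to(T_{M_0}\otimes\F)/\g_{M_0}$. So brackets map into $E_{M_0}$ for every $M_0$, and $\g$ is a Lie algebra. It follows that the words of length at most $j$ span a space of operators on $k(Y)$ of dimension at most $\binom{j+d}d$.

Let $A$ be very ample on $Y$, trivialised by a rational section. Let $U_j\subset H^0(Y,mA)\otimes_k\F$ be the annihilator of the words of length $<j$. By $(*)$ there is an integral injection
$$U_j/U_{j+1}\to(\g_{M_0}\otimes\dots\otimes\g_{M_{j-1}})^\vee\otimes A^m\qquad(M_0=Y).$$
So $U_j/U_{j+1}$ has slope at most $m\deg A-j\eps$. The quotient $U_0/\bigcap U_j$ of a trivial bundle has degree $\ge0$. Hence at least half of its dimension comes from the indices $j\le2m\deg A/\eps$, and this dimension is $O(m^d)$.

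The space $\bigcap U_j$ is stable under $\g$. It is therefore spanned by linear relations over the field of constants of $\g$. So this field has a finitely generated subfield $B$ such that $B\cdot k(Y)$ has transcendence degree at most $d$ over $B$. We may take $B$ algebraically closed in $B\cdot k(Y)$. On any model $M$ of $B\cdot k(Y)$, the relative tangent space $H$ contains $\g_M$, so it equals $\g_M$. Thus $H$ has degree at least $\eps$ on every such model.

By \cite[Th.\ 2.1]{AK}, we can choose $M$ with a toroidal morphism to a smooth projective model of $B$. The relative vector fields that are logarithmic along the vertical boundary form a vector bundle $H^{\log}$. The fibres are not uniruled, because $Y$ is not. A foliation whose canonical class is not pseudo-effective is uniruled (see \cite[Th.\ 4.7]{CP}). So $-\det H^{\log}$ is pseudo-effective, and $\deg H^{\log}\le0$.

Consider a place centred on the vertical boundary. Some element of $B$ has positive order there. A derivation which kills it and is integral on the valuation ring is logarithmic. So at every place, the lattices of $H$ given by higher and higher models are eventually contained in that of $H^{\log}$. By monotone convergence $\eps\le\deg H^{\log}$, a contradiction.
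\end{proof}

Let $r$ be the differential transcendence degree of $\K$ over $k$. We fix a model $M$ as in Lemma \ref{pos}, for $\eps=\mu_0/(2r+2)$.

{\bf Step III.} The symbols.

Let $F_j\subset\K$ be the field generated by the derivatives of order at most $j$ of elements of $k(M)$. Put $W_j=\Omega_{F_j/k}\otimes\K$. For $j\ge j_0$ there are $u_1,\dots,u_r\in k(M)$, independent of $j$, such that $F_j=F_{j-1}(\delta^ju_1,\dots,\delta^ju_r)$ is purely transcendental over $F_{j-1}$. Moreover the elements of $\delta F_{j-1}$ are affine functions of the $\delta^ju_l$ over $F_{j-1}$.

For $\varphi\in F_j$, let $\sigma_j\varphi\in\K^r$ be the vector of its partial derivatives in the $\delta^ju_l$. Then $\sigma_{j+1}\delta\varphi=\sigma_j\varphi$. At each place put
$$q_j=\inf\{\ord\det(\sigma_j\varphi_1,\dots,\sigma_j\varphi_r):\varphi_l\in\cO\cap F_j\}.$$
Homogeneous $\varphi_l$ suffice, because their differentials generate the same $\cO$-module. The sequence $q_j$ is non-increasing. Let $q$ be its limit.

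\begin{lemma}\label{symb}
The function $q$ is integrable, and $\int q\ge0$.
\end{lemma}

\begin{proof}
We use the following theorem of Demailly (see \cite[Th.\ 0.5 and Cor.\ 2.38]{Dem}). Let $Z$ be smooth and projective, and let $\mathcal V\subset T_Z$ be a saturated subsheaf of rank $d$, possibly singular. Suppose that the image of $\Omega_Z^d$ in $\det\mathcal V^\vee$ contains a line bundle $R$. Let $L$ be a $\mathbb Q$-line bundle with $R+L$ big. Then there is a non-zero jet differential on $\mathcal V$ with values in a positive multiple of $L$. Here a jet differential is locally a weighted homogeneous regular function on the closure, in a jet space of $Z$, of the jets tangent to $\mathcal V$ at general points.

Let $\mathcal V$ consist of the derivations of $F_j$ that are proportional to $\delta$ on $F_{j-1}$. It has rank $r+1$. Let $S$ be a finite set of homogeneous generators of $F_j$, closed under inversion. Put
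$$b_S=\min\{\ord\det(\delta\varphi_l,\sigma_j\varphi_l)_{0\le l\le r}:\varphi_l\in S\cap\cO\}.$$
Choose a $\mathbb G_m$-equivariant smooth projective model $Z$ of $F_j$ on which all $\varphi\in S$ are morphisms to $\mathbb P^1$. We also require that the image $R$ of $\bigwedge^{r+1}\bigoplus_S\varphi^*\Omega_{\mathbb P^1}$ in $\det\mathcal V^\vee$ be invertible. Degrees of linearised line bundles on $Z$ are defined by means of homogeneous rational sections, and $\deg R=-\int b_S$.

Apply the theorem to $L=\tau A-R$, where $A$ is ample and $\tau>0$ is rational. We may take the jet differential to be an eigenvector for $\mathbb G_m$. If $a$ is a differential indeterminate, the powers of $a\delta$ define a generic jet tangent to $\mathcal V$. Evaluating on it, we get a non-zero polynomial in $a,\delta a,\dots$. A non-zero coefficient is a homogeneous section of a multiple of $L$. It is integral at every place, because $\delta\cO\subset\cO$. So $\deg L\ge0$. Letting $\tau\to0$ gives $\int b_S\ge0$.

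Put $c_j=\min\{\ord\delta\varphi:\varphi\in\cO\cap F_{j-1}\}$. As $S$ grows, $b_S$ decreases to a limit which is at most $q_j+c_j$. So $\int(q_j+c_j)\ge0$. The $c_j$ are integrable and decrease to $0$, and $q_{j_0}$ is bounded above by an integrable function. The lemma follows by monotone convergence.
\end{proof}

{\bf Step IV.} The local structure.

At almost every place we can now choose $j$ with $q_j=q$ and $t\in F_j$. Let $\varphi_1,\dots,\varphi_r$ realise $q_j$. For $K>j$ we have $F_K=F_j(\delta^i\varphi_l:1\le i\le K-j)$.

The residues of these generators are algebraically independent over the residue field of $F_j$. Otherwise, take a relation of least order $K$ and of least degree in the variables of that order. It lifts to a polynomial $\Phi$ over $\cO\cap F_{K-1}$, whose value has positive order and one of whose partial derivatives is a unit. Using $\Phi/t$ as one of the functions in the definition of $q_K$, we get $q_K<q$, which is absurd.

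On $F_j$ we may write $\delta=\xi_0+\sum_l(\delta\varphi_l)\xi_l$, where the $\xi_l$ are derivations of $F_j$. By the independence just proved, they all preserve $\cO\cap F_j$, and one of them takes $t$ to a unit. So the valuation $w$ induced on $F_j$ is transverse.

Suppose that $w$ is not divisorial. Apply Lemma \ref{transv} with homogeneous generators, and replace $s_m$ by a non-zero homogeneous component. Its poles have intensity $O(m)$, hence so do its zeros. So the places inducing $w$ have measure zero. As there are countably many possibilities for $w$, almost every place is divisorial on $F_j$.

Therefore $\Theta_K=\cO\cdot d(\cO\cap F_K)$ is a lattice in $W_K$. For $K>j$, a basis of it consists of a basis of $\Theta_j$ and the $d\delta^i\varphi_l$. The union $\Theta$ of the $\Theta_K$ is stable under the Lie derivative $L_\delta$, and meets every finite-dimensional subspace of $\Omega_{\K/k}$ in a lattice.

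We give $W_K$ the smaller lattices $\Lambda_K$, generated by the $d\delta^i\varphi$ with $i\le K$ and $\varphi$ regular on $M$ at the centre of the place.

\begin{lemma}\label{total}
We have $\limsup_{K\to\infty}\deg W_K/K\le0$.
\end{lemma}

\begin{proof}
Let $e_K$ be the exterior product of a homogeneous generator of $\det W_{j_0}$ and the $d\delta^iu_l$ with $j_0<i\le K$. At almost every place,
$$\ord_{\Lambda_K}e_K\le\ord_{\Theta_K}e_K=-Kq+O(1).$$
By Lemma \ref{symb} and Fatou's lemma, it suffices to bound $K^{-1}\ord_{\Lambda_K}e_K$ above by an integrable function.

Consider the places centred in one of finitely many affine charts of $M$. Another choice of the $u_l$ multiplies $e_K$ by the $(K-j_0)$-th power of a fixed element, so we may take the $u_l$ regular on the chart. Let $x_1,\dots,x_N$ be coordinates on the chart. There is a non-zero homogeneous differential polynomial $Q$ in the $x_a$ such that each $Q\,d\delta^{j_0}x_a$ is a combination, with differential polynomial coefficients, of the $d\delta^{j_0}u_l$ and of forms $d\delta^ix_b$ with $i<j_0$. Applying powers of $L_\delta$, we get
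$$Q\,d\delta^Kx_a\in\Lambda_{K-1}+\sum_l\cO\,d\delta^Ku_l .$$
So $\ord_{\Lambda_K}e_K$ increases by at most $N\ord Q$ at each step.
\end{proof}

{\bf Step V.} The foliation.

{\bf Substep V.1.} The module generated by $P_0$ has finite dimension.

Put $P_K=\sum_{i\le K}L_\delta^iP_0\subset W_K$. The operator $L_\delta^i$ induces an integral linear surjection $P_0\to P_i/P_{i-1}$. So $\mu_{\min}(P_K)\ge\mu_0$. In the same way, $\mu_{\min}(W_K)\ge-C$ with $C$ independent of $K$.

Suppose that $\dim P_K>K$ for all $K$. Let $E\subset W_K^\vee$ be the largest subspace with $\mu_{\min}\ge\eps$. Since $\dim W_K=rK+O(1)$, we have
$$\deg W_K\ge K\mu_0-\eps rK-C\dim E-O(1).$$
By Lemma \ref{total}, $\dim E\to\infty$. The forms $d\delta^i\varphi$ with $\varphi\in k(Y)$ and $i\le K$ span a subspace of bounded codimension in $W_K$. So for large $K$, the space $E$ does not annihilate all of them.

View $E$ as a space of derivations $F_K\to\K$. Let $E_i\subset T_M\otimes\K$ be spanned by the restrictions to $k(M)$ of the $({\rm ad}\,\delta)^l\xi$, with $\xi\in E$ and $l\le i$. There are integral linear surjections $E\to E_i/E_{i-1}$, so $\mu_{\min}(E_K)\ge\eps$. By the previous paragraph, $E_K$ does not annihilate $k(Y)$. This contradicts the choice of $M$.

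{\bf Substep V.2.} The Bott connection.

The torsion submodule $\mathcal T$ of the finitely generated $\K[L_\delta]$-module $\Omega_{\K/k}$ is finite-dimensional, and we have shown that it contains $P_0$. Contraction with $\delta$ is integral, so it vanishes on $P_0$. Thus $P=\mathcal T\cap\ker i_\delta$ contains $P_0$. It is stable under $L_\delta$.

The space $P$ is integrable, as is known in control theory (compare \cite{AMP}). Indeed, $d$ induces a linear map $\mathcal T\to\bigwedge^2(\Omega_{\K/k}/\mathcal T)$ which commutes with $L_\delta$. The module $\Omega_{\K/k}/\mathcal T$ is free, so $L_\delta$ raises the total order of every non-zero element of the target. Hence the map vanishes. If $P\ne\mathcal T$, choose $\tau\in\mathcal T$ with $\tau(\delta)=1$. For $\omega\in P$ we then have $d\omega\equiv\tau\wedge L_\delta\omega\equiv0$ modulo $P$. So $P$ is the conormal space of a foliation $\mathcal G$ on some $F_j$.

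Let $P'\subset P$ be a non-zero subspace stable under $L_\delta$, and let $\theta$ be a homogeneous generator of $\det P'$. Then $L_\delta\theta=V\theta$, where $V$ has weight $1$. At a place, write $\theta=t^{N(P')}\theta_0$, where $\theta_0$ generates $\det(P'\cap\Theta)$. Since $\Theta$ is stable, $V-N(P')\,\delta t/t\in\cO$. So $V(g)$ has only simple poles, with residues $N(P')$.

We claim that $N(P)$ is integrable. Writing $\theta$ in terms of differentials of homogeneous elements bounds its negative part as required in Theorem \ref{res} (iii). This settles case (a).

In case (b), take the orbifold given by Conjecture \ref{CR}. Almost every place restricts to a trivial or a divisorial valuation of $F_j$. In the second case the divisor is not invariant, because $\delta$ is integral, tangent to $\mathcal G$ and not logarithmic. So the place is centred at a regular point of $\mathcal G$. In a chart at that point, $\theta=a\theta_1$, where $\theta_1$ does not vanish and $d\theta_1=\omega\wedge\theta_1$ with $\omega$ regular. Then $V=\delta a/a+\omega(\delta)$, and $N(P)=\ord a$. This is the order of the place along a fixed $\mathbb Q$-Cartier divisor, which is integrable. The claim is proved.

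Now give $P$ the lattices $P\cap\Theta$. They contain the lattices $P\cap\Lambda_j$, with integrable index by the claim. So $P$ is an adelic vector bundle, and its subspace $P_0$ has positive degree. Let $P'$ be the first step of its Harder--Narasimhan filtration. The operator $L_\delta$ induces an integral linear map $P'\to P/P'$, which vanishes for reasons of slope. So $P'$ is stable, and
$$\int N(P')=\deg P'>0 .$$
This contradicts Theorem \ref{res} (ii). Hence $Y$ is not of general type, and Theorem \ref{main} is proved.\qed

{\bf N.B.} Conjecture \ref{CR} enters only through the integrability of $N(P)$ in case (b). Steps I to IV and Substep V.1 are unconditional in both cases.

\end{document}
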